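# Kähler groups acting on CAT(0) cube complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every action of a Kähler group on a complete CAT(0) cube complex virtually factors, on a nonempty invariant convex set, through a subgroup of a product of surface groups and a free abelian group. This covers all finite-dimensional complexes and all locally finite ones, with no hypothesis on the action. In particular it removes both the local finiteness and the boundary hypothesis from the factorization theorem of Delzant and Py. The proof rests on a dichotomy for multi-ended subgroups of Kähler groups. As a further application, irreducible cocompact lattices in products of Hermitian simple Lie groups have property FW.

## 1. Introduction

Throughout, $(M,\omega)$ is a compact connected Kähler manifold of complex dimension $n$, and $\Gamma=\pi_1(M)$. For $H<\Gamma$ put $M_H=H\backslash\widetilde M$. The subgroup $H$ is *multi-ended* if $M_H$ has at least two ends. A *fibration* is a proper surjective holomorphic map with connected fibers onto a Riemann surface. A manifold *fibers* if it admits a fibration.

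### Previous results

Actions of Kähler groups on trees were studied by Gromov and Schoen [GS], and by Delzant [De] in the parabolic case. Delzant and Gromov [DG] and Napier and Ramachandran [NR95, NR08] showed that a covering of $M$ with at least three ends, or three filtered ends, fibers. Two ends do not suffice, as Cousin's covering of an abelian variety shows. Py [Py] treated homomorphisms to Coxeter groups and right-angled Artin groups.

The strongest result I know for general cube complexes is the following.

**Theorem (Delzant–Py [DP, Theorem A]).** *Let $\Gamma$ act essentially on a finite-dimensional, locally finite, irreducible CAT(0) cube complex $X$, with no invariant Euclidean flat and no fixed point in $\partial_\infty X$. Then a finite cover of $M$ fibers over a hyperbolic surface, and the kernel of the induced map on fundamental groups fixes a point of $X$.*

They deduce that a Kähler group acting properly and cocompactly on a CAT(0) cube complex is virtually a product of surface groups and a free abelian group. In [DP, §5] they raise two problems: to remove local finiteness, and to remove the hypothesis on $\partial_\infty X$. We solve both.

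### New results

Let $\Gamma_1<\Gamma$ have finite index. Call a surjection $q:\Gamma_1\to Q$ **basic** if one of the following holds:

* $Q=\mathbb Z$ and $\ker q$ is finitely generated;
* $q$ is induced by a fibration $M_{\Gamma_1}\to\Sigma$ onto a closed surface of genus at least 2, and the fundamental group of a smooth fiber surjects onto $\ker q$.

In both cases $\ker q$ is finitely generated.

An *infinite cube* in a cube complex is an infinite strictly ascending chain of cubes. A CAT(0) cube complex is complete exactly when it has no infinite cube [Le, Theorem A.6]. Finite-dimensional complexes and locally finite complexes are complete.

**Theorem A.** *Let $\Gamma$ act on a CAT(0) cube complex $X$. There are a normal subgroup $\Gamma_0$ of finite index and basic homomorphisms $q_i:\Gamma_0\to Q_i$, $1\le i\le r$ (possibly $r=0$), such that*
$$N=\ker\big(\Gamma_0\to Q_1\times\dots\times Q_r\big)$$
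*is normal in $\Gamma$ and has the following properties.*

1. *If $X$ is complete, then $N$ fixes a point of $X$.*
2. *For arbitrary $X$ and a base vertex $o$, the number of pairwise disjoint hyperplanes separating $o$ from $go$ is bounded independently of $g\in N$.*

In case 1, the fixed set of $N$ is a nonempty closed convex $\Gamma$-invariant set, on which $\Gamma_0$ acts through its image in $\prod Q_i$.

An action is *essential* if every halfspace contains orbit points arbitrarily far from its hyperplane. The next statement contains the theorem of Delzant and Py.

**Theorem B.** *Let $\Gamma$ act essentially on a complete irreducible CAT(0) cube complex $X$ that is not a point. Then the kernel of some basic homomorphism $q$ acts trivially on $X$. If $X$ is finite-dimensional and $\Gamma$ preserves no geodesic line, then $q$ is induced by a fibration of a finite cover of $M$ over a hyperbolic surface.*

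We also obtain a fixed point criterion, and we remove cocompactness from the applications in [DP].

**Corollary C.**

1. *Every action of $\Gamma$ on a complete CAT(0) cube complex has a fixed point if and only if no finite-index subgroup of $\Gamma$ surjects onto $\mathbb Z$.*
2. *$\Gamma$ acts with finite vertex stabilizers on a complete CAT(0) cube complex if and only if a finite-index subgroup maps with finite kernel into a finite product of surface groups and copies of $\mathbb Z$.*
3. *If $\Gamma$ has such an action and $M$ is aspherical, then a finite cover of $M$ is biholomorphic to a topologically trivial principal torus bundle over a product of Riemann surfaces.*

The main new ingredient deals with coverings that have only two ends.

**Theorem D.** *Let $H<\Gamma$ be multi-ended. Then $H$ contains the kernel of a basic homomorphism, or $H\backslash\Gamma/H'$ is finite for every multi-ended subgroup $H'<\Gamma$.*

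Call a multi-ended subgroup **standard** if it contains the kernel of a basic homomorphism, and **exceptional** otherwise. I do not know whether exceptional subgroups exist. They are the only reason for the completeness hypothesis above. For the following groups they can be excluded.

**Theorem E.** *Let $\Gamma$ be an irreducible cocompact lattice in a product of at least two connected, center-free, noncompact simple Lie groups of Hermitian type. Then every action of $\Gamma$ on an arbitrary CAT(0) cube complex has bounded orbits. That is, $\Gamma$ has property FW.*

Cornulier [Co] conjectured FW for irreducible lattices in products of noncompact simple Lie groups, and proved it when a factor has property (T). Actions on finite-dimensional complexes are treated in [CFI]. Theorem E covers the cocompact irreducible lattices in $\mathrm{PSL}_2(\mathbb R)^m$ and $\mathrm{PU}(k,1)^m$, $m\ge2$, which are listed among the remaining cases in [Zh].

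### Method

Delzant and Py use strongly separated hyperplanes and nonamenability of a Schreier graph to construct two plurisubharmonic functions. We use neither. By results of Napier and Ramachandran, a multi-ended covering that does not fiber carries a proper pluriharmonic function (§2). Stokes' theorem then forces its level sets to meet those attached to any other multi-ended subgroup, unless the two functions are affinely related (§3). This step is a relative of Gromov's cup product lemma, and it yields Theorem D. Finally, an exceptional halfspace stabilizer produces an infinite cube (§4).

## 2. Coverings that do not fiber

We use the following known results. Here $Y=M_H$ is a connected covering of $M$.

**(F1)** If $Y$ has at least three ends, it fibers [NR95, Theorem 3.4].

**(F2)** Let $E$ be an end of $Y$ with compact smooth boundary. It is *hyperbolic* if the harmonic measure of its ideal boundary, a harmonic function $\overline E\to[0,1)$ vanishing on $\partial E$, is nonzero. Otherwise it is *parabolic*. A hyperbolic end is *regular* if this function tends to 1 at infinity. If $Y$ has at least two ends and one of them is hyperbolic and not regular, then $Y$ fibers [NR16, Theorem 5.4].

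**(F3)** A parabolic end $E$ carries a proper harmonic function $\overline E\to[0,\infty)$ vanishing on $\partial E$. This is Nakai's theorem; see [NR95], and the arXiv version of [NR08] for the construction of the Evans–Selberg potential.

**(F4)** Let $u$ be a proper pluriharmonic map from $Y$ to an open interval. If its lift to $\widetilde M$ has a disconnected level set, then $Y$ fibers [DP, §3.1].

**(F5)** If $Y$ fibers, then $Y\to M$ factors through a finite cover $M_1$ of $M$ that has a fibration, in such a way that $Y\to M_1$ maps fibers into fibers. See [DG, §5.6]; we use the formulation in [DP, §3.4].

Put $d^c=i(\bar\partial-\partial)$. If $u$ is pluriharmonic and $dv=d^cu$, then $u+iv$ is holomorphic. The following is the usual cutoff argument; compare [Li].

**Lemma 1.** *Let $n\ge2$, and let $\beta$ be a smooth 1-form on $Y$ with $\int_{B(y_0,R)}|\beta|^2=O(R)$. If $d\beta$ is primitive of type $(1,1)$, or is of type $(2,0)$, then $d\beta=0$.*

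*Proof.* In both cases $d\beta\wedge d\bar\beta\wedge\omega^{n-2}$ is a nonzero constant times $|d\beta|^2\omega^n$. Choose a cutoff $\eta$ equal to 1 on $B(y_0,R)$, supported in $B(y_0,2R)$, with $|d\eta|\le2/R$. Stokes' theorem gives
$$\int\eta^2|d\beta|^2\le C\int|\eta|\,|d\eta|\,|\beta|\,|d\beta|.$$
Hence $\int\eta^2|d\beta|^2\le C^2\int|d\eta|^2|\beta|^2=O(1/R)$. Let $R\to\infty$. ∎

The next proposition combines ideas from [NR95], [Su] and [DP, §3.4]. We prove it in the form we need.

**Proposition 2.** *Suppose that $H$ is multi-ended and $Y=M_H$ does not fiber. Then $n\ge2$, and there is a proper surjective pluriharmonic function $u:Y\to I$ onto an open interval with the following properties.*

1. *$|du|$ is bounded, and there is a constant $\Phi$ such that $\int_A|du|^2\le\Phi\,(\sup_Au-\inf_Au)$ for every nonempty relatively compact open set $A$.*
2. *For each regular value $a$, the level $L_a=u^{-1}(a)$ is connected and $\pi_1(L_a)\to H$ is onto. In particular $H$ is finitely generated.*
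3. *For each regular value $a$, every leaf of the foliation of $L_a$ defined by $d^cu$ is dense in $L_a$.*

*Proof.* We have $n\geq 2$ because a Riemann surface fibers over itself. By (F1), there is a compact connected smooth domain $K$ whose complement consists of two ends $E_+$ and $E_-$. By (F2) and (F3), there are proper harmonic functions
$$h_\pm:\overline{E}_\pm\to[0,b_\pm),\qquad 0<b_\pm\le\infty,$$
vanishing on $\partial E_\pm$. Scale them to have flux 1.

*Construction.* Choose positive regular values $t_j^\pm\uparrow b_\pm$, and put
$$\Omega_j=K\cup\{h_+\le t_j^+\}\cup\{h_-\le t_j^-\}.$$
By the maximum principle, every component of $\{h_\pm\le t_j^\pm\}$ meets $\partial E_\pm$. Let $u_j$ be harmonic on $\Omega_j$ and equal to constants $c_j^+>c_j^-$ on the two parts of the boundary. Choose these constants so that the maximum and minimum of $u_j$ on $\Omega_1$ are $1$ and $-1$. Let $\Phi_j>0$ be its flux.

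On $\overline E_\pm\cap\Omega_j$, the function $u_j\mp\Phi_jh_\pm$ is constant on the outer boundary and has zero flux there. By Hopf's lemma, its maximum and minimum are attained on $\partial E_\pm$. Therefore
$$|u_j\mp\Phi_jh_\pm|\le1\quad\text{on }\overline E_\pm\cap\Omega_j.\tag{1}$$
In particular $\Phi_jt_1^+\le2$. After passing to a subsequence, $\Phi_j\to\Phi$ and $u_j$ converges locally uniformly to a nonconstant harmonic function $u$. If $\Phi=0$, then (1) shows that $u$ attains its maximum on $\Omega_1$, which is impossible. So $\Phi>0$.

If $b_+=\infty$, then (1) gives $u\to+\infty$ along $E_+$. If $b_+<\infty$, we may assume that $c_j^+$ has a finite limit $c^+$. The maximum principle then gives $|u_j-c_j^+|\le C(b_+-h_+)$ on $E_+\cap\Omega_j$, with $C$ independent of $j$. So $u\to c^+$ along $E_+$. The same reasoning applies to $E_-$.

Thus $u$ has a limit in $[-\infty,\infty]$ at each end. By the maximum principle, it maps $Y$ properly onto the open interval $I$ between these limits. Its flux through each regular level is $\Phi$, so the coarea formula gives the inequality in part 1.

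*Bounded gradient.* Fix $r_0>0$ smaller than the injectivity radius of $M$, and put $p=2n-1$. Given $y\in Y$ with $du(y)\ne0$, let $x$ maximize $(r_0-d(y,x))^p|du(x)|$ on $\overline{B}(y,r_0)$. Put $s=(r_0-d(y,x))/2$ and $m=|du(x)|$. Then $|du|\le2^pm$ on $B(x,s)$. The mean value inequality holds with a uniform constant because $Y$ covers $M$, so
$$m^2\le Cs^{-2n}\int_{B(x,s)}|du|^2\le C\,\Phi\,2^{p+1}s^{-p}m.$$
Hence $r_0^p|du(y)|\le(2s)^pm$ is bounded independently of $y$. This completes part 1.

*Pluriharmonicity.* Part 1 gives $\int_{B(y_0,R)}|du|^2=O(R)$. Since $u$ is harmonic, $dd^cu$ is primitive. Lemma 1 gives $dd^cu=0$.

*Levels and leaves.* Part 2 follows from (F4). The form $d^cu$ is closed and nowhere zero on the compact connected manifold $L_a$. So either all its leaves are dense, or its group of periods is $c\mathbb Z$ for some $c>0$. In the second case, part 2 shows that $c\mathbb Z$ is also its group of periods on $Y$. Then $\exp(2\pi(u+iv)/c)$, where $dv=d^cu$, is a proper holomorphic map from $Y$ to an annulus. Its Stein factorization is a fibration, contrary to the hypothesis. ∎

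## 3. Multi-ended subgroups

### 3.1. Preliminaries

**Lemma 3.**

1. *Conjugates of basic homomorphisms by elements of $\Gamma$ are basic. So are their restrictions to finite-index subgroups, regarded as maps onto their images.*
2. *Let $q:\Gamma_1\to Q$ be a surjection with finitely generated kernel $K$, where $Q$ is $\mathbb Z$ or the fundamental group of a closed orientable surface of positive genus. If $K\cap H$ has finite index in $K$, then $K\cap\Gamma_2\subset H$ for some finite-index subgroup $\Gamma_2<\Gamma_1$.*

*Proof.* 1. Only the restriction to $\Gamma_2<\Gamma_1$ in the fibered case needs comment. Lift the fibration to $M_{\Gamma_2}\to\Sigma_2$, where $\Sigma_2\to\Sigma$ is the covering defined by $q(\Gamma_2)$. The preimage in $M_{\Gamma_2}$ of a smooth fiber of $M_{\Gamma_1}\to\Sigma$ has
$$[\Gamma_1:\Gamma_2\ker q]=\deg(\Sigma_2\to\Sigma)$$
components. So the lifted map has connected fibers, and the fundamental group of a smooth fiber surjects onto $\Gamma_2\cap\ker q$.

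2\. Since $K$ is finitely generated, $K\cap H$ contains a characteristic subgroup $K'$ of finite index in $K$. It suffices to find a finite-index subgroup of $\Gamma_1/K'$ meeting $K/K'$ trivially. The centralizer of $K/K'$ has finite index. It is a central extension of a finite-index subgroup $Q'<Q$ by a finite abelian group $A$. If $Q'\cong\mathbb Z$, this extension splits. Otherwise $H^2(Q';A)\cong A$, and restriction to a subgroup of index $d$ is multiplication by $d$. The extension therefore splits over a subgroup of index $|A|$. ∎

**Lemma 4.** *If $H$ is multi-ended and $M_H$ fibers, then $H$ is standard.*

*Proof.* Let $M_{\Gamma_1}\to\Sigma$ be the fibration given by (F5). The image $K$ of the fundamental group of a smooth fiber is a finitely generated normal subgroup of $\Gamma_1$, and $\Gamma_1/K$ is the orbifold fundamental group of the base [Ca]. A general fiber of $M_H$ finitely covers a smooth fiber of $M_{\Gamma_1}$, so $[K:K\cap H]<\infty$. Since $H$ has infinite index, $\Gamma_1/K$ is infinite. Thus the base orbifold is finitely covered by a closed surface of positive genus.

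Replace $\Gamma_1$ by the corresponding subgroup, and shrink it further using Lemma 3. Replace $H$ by $H\cap\Gamma_1$, which is still multi-ended. Now $K\subset H$ and $\Gamma_1/K=\pi_1(\Sigma)$.

If $\Sigma$ has genus at least 2, we are done. If it has genus 1, then $\mathbb Z^2/(H/K)$ has at least two ends, so $H/K$ is infinite cyclic. Hence $H$ is finitely generated and has finite index in the kernel of a surjection $\Gamma_1\to\mathbb Z$. Lemma 3 shows that $H$ is standard. ∎

**Lemma 5.** *Let $C,C'\subset\widetilde M$ be closed sets that are invariant and cocompact under subgroups $H,H'$ respectively. Then $H\cap H'$ acts cocompactly on $C\cap C'$. Moreover $\{g\in\Gamma:C\cap gC'\ne\emptyset\}$ is a finite union of double cosets $HgH'$.*

*Proof.* Write $C=HD$ and $C'=H'D'$ with $D,D'$ compact. The set $F=\{\gamma\in\Gamma:D\cap\gamma D'\neq\emptyset\}$ is finite, and the set in the second assertion is $HFH'$.

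For each $\gamma\in F\cap HH'$, fix a factorization $\gamma=h_\gamma^{-1}h'_\gamma$ with $h_\gamma\in H$ and $h'_\gamma\in H'$. If $x\in hD\cap h'D'$, then $\gamma=h^{-1}h'$ lies in $F$, and $hh_\gamma^{-1}=h'(h'_\gamma)^{-1}$ lies in $H\cap H'$. So $x\in(H\cap H')h_\gamma D$. ∎

### 3.2. The crossing lemma

Fix a multi-ended subgroup $H$ such that $M_H$ does not fiber, and let $u:M_H\to I$ be as in Proposition 2. From now on we use the same letter for a function or form and for its lifts. Fix a compact interval $J\subset I$ with nonempty interior, and put $C=u^{-1}(J)\subset\widetilde M$.

Let $H'$ be any multi-ended subgroup. Choose a proper map $\varphi:M_{H'}\to B$ and a form $\theta$ as follows.

* If $M_{H'}$ fibers, let $\varphi$ be a fibration. Put $\theta=\varphi^*\sigma$, where $\sigma\geq 0$ is a nonzero smooth 2-form with compact support on the surface $B$.
* Otherwise let $\varphi$ be the function given by Proposition 2, so that $B$ is an interval. Put $\theta=\psi(\varphi)\,d\varphi\wedge d^c\varphi$, where $\psi\in C_c^\infty(B)$ is nonnegative and nonzero.

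In both cases $\theta$ is a nonzero closed semipositive $(1,1)$-form with compact support on $M_{H'}$. Let $C'\subset\widetilde M$ be the support of its lift.

**Lemma 6.** *If $C\cap C'=\emptyset$, then $B$ is an interval and $\varphi=cu+c'$ on $\widetilde M$ for constants $c\ne0$ and $c'$.*

*Proof.* Let $Z=M_{H\cap H'}$. By Lemma 5, the map $(u,\varphi):Z\to I\times B$ is proper. So for $\chi\in C_c^\infty(I)$ we may define
$$\Lambda(\chi)=\int_Z\chi(u)\,du\wedge d^cu\wedge\theta\wedge\omega^{n-2}.$$
If $\int_I\chi=0$, then $\chi=\kappa'$ for some $\kappa\in C_c^\infty(I)$. The integrand is then the differential of the compactly supported form $\kappa(u)\,d^cu\wedge\theta\wedge\omega^{n-2}$, so $\Lambda(\chi)=0$. Thus $\Lambda(\chi)$ is a constant multiple of $\int_I\chi$.

By hypothesis, $\Lambda(\chi)=0$ whenever $\chi$ is supported in $J$. Hence $\Lambda=0$. The integrand is nonnegative when $\chi\ge0$, so
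$$du\wedge d^cu\wedge\theta\wedge\omega^{n-2}\equiv0.$$
On the open set where $\theta\neq0$, this says that $\partial u\wedge\partial\varphi=0$. When $B$ is a surface, we read $\varphi$ in a local holomorphic coordinate. By analytic continuation,
$$\partial u\wedge\partial\varphi=0\quad\text{on }Z.\tag{2}$$

We will use the following consequence of Proposition 2(3). If $a$ is a regular value of $u$, then $\{u=a\}\subset Z$ contains no nonempty compact submanifold $F$ with
$$TF=\ker du\cap\ker d^cu.\tag{3}$$
Indeed, a component of $F$ would project onto a compact leaf in $L_a$.

Suppose that $B$ is a surface. Choose a point of $Z$ at which both $u$ and $\varphi$ take regular values, and let $F$ be the component through that point of the fiber of $\varphi$. By (2), $u$ is constant on $F$ and (3) holds. Since $(u,\varphi)$ is proper, $F$ is compact. This is impossible, so $B$ is an interval.

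Suppose next that $du\wedge d\varphi\not\equiv0$. Then the image of $(u,\varphi)$ has interior. By Sard's theorem, it contains a regular value $(a,b)$ such that $a$ is a regular value of $u$. The fiber $F$ over $(a,b)$ is compact and has real codimension 2. By (2), $\ker du\cap\ker d^cu\subset\ker d\varphi$ along $F$. So (3) holds, which is again impossible.

Thus $du\wedge d\varphi\equiv0$. Near a point where $du\ne0$, we can write $\varphi=f(u)$. Then $0=dd^c\varphi=f''(u)\,du\wedge d^cu$, so $f$ is affine. The conclusion follows by real analyticity. ∎

### 3.3. Proof of Theorem D

Let $H$ be exceptional. By Lemma 4, $M_H$ does not fiber, so §3.2 applies. Let $P$ be the group of all $g\in\Gamma$ such that $u\circ g$ is an affine function of $u$. Writing $u\circ g=\rho(g)\circ u$ defines an action $\rho$ of $P$ on $I$ by affine bijections.

*We claim that $[P:H]<\infty$.* Since $u$ is proper on $M_H$, for every $x\in\widetilde M$ and every compact $J'\subset I$,
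$$\{g\in\Gamma:u(gx)\in J'\}\ \text{ is a finite union of cosets }Hg.\tag{4}$$
Hence $H$ has finite index in $\ker\rho$, and $\rho(P)$ has finite point stabilizers and closed discrete orbits in $I$.

Suppose that $\rho(P)$ is infinite. Its subgroup of increasing maps is torsion-free, so it acts freely on $I$. It is therefore infinite cyclic and acts cocompactly on $I$. Its preimage $P^+<P$ then acts cocompactly on $\widetilde M$, so $P^+$ has finite index in $\Gamma$. The kernel of $\rho:P^+\to\mathbb Z$ contains the finitely generated group $H$ with finite index. By Lemma 3, $H$ is standard. This contradiction proves the claim.

Now let $H'$ be multi-ended, with $\varphi$ and $C'$ as in §3.2. For $g\in\Gamma$, apply Lemma 6 to $gH'g^{-1}$, $\varphi\circ g^{-1}$ and $gC'$. Either $C\cap gC'\ne\emptyset$, or $\varphi\circ g^{-1}$ is an affine function of $u$.

By Lemma 5, the elements of the first kind lie in finitely many double cosets $HgH'$. If $g$ and $g_0$ are both of the second kind, then $gg_0^{-1}\in P$. By the claim, the elements of the second kind lie in finitely many cosets $Hg$. So $H\backslash\Gamma/H'$ is finite. ∎

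## 4. Cube complexes

Let $\Gamma$ act on an arbitrary CAT(0) cube complex $X$ with base vertex $o$. We regard halfspaces as sets of vertices.

### 4.1. Three kinds of halfspaces

We use the familiar correspondence between halfspaces and multi-ended subgroups, which goes back to Sageev [Sa].

Let $\mathcal H$ be the set of halfspaces $\mathfrak h$ such that both $\mathfrak h$ and its complement meet $\Gamma o$. Fix a finite symmetric generating set of $\Gamma$. Every member of $\mathcal H$ has a translate separating $o$ from $so$ for some generator $s$. Only finitely many halfspaces separate two given vertices, so $\mathcal H$ consists of finitely many $\Gamma$-orbits.

Call $\mathfrak h\in\mathcal H$ *deep* if infinitely many of its translates contain $o$ and infinitely many do not. Otherwise call it *shallow*.

Suppose that exactly $m$ members of an orbit of halfspaces contain $o$. Then the same holds for every point of $\Gamma o$, so at most $2m$ members separate two points of $\Gamma o$. The same argument applies to complements. Hence there is a constant $m_0$ such that
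$$\text{at most $m_0$ shallow halfspaces separate any two points of }\Gamma o.\tag{5}$$

If $\mathfrak h$ is deep, its stabilizer $H$ is multi-ended. To see this, identify the vertex set $H\backslash\Gamma$ of the Schreier graph with $\Gamma\mathfrak h$ by $Hg\mapsto g^{-1}\mathfrak h$. The translates containing $o$ form an infinite set with infinite complement. An edge $(Hg,Hgs)$ joins this set to its complement only if $g^{-1}\mathfrak h$ separates $o$ from $so$, and there are finitely many such edges. So the Schreier graph has at least two ends, and hence so does $M_H$.

Call a deep halfspace *standard* or *exceptional* according to its stabilizer. These notions are invariant under $\Gamma$ and under taking complements.

**Lemma 7.** *There is a constant $L$ bounding the length of every chain $\mathfrak h_1\supsetneq\dots\supsetneq\mathfrak h_l$ in $\mathcal H$ that has an exceptional member.*

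*Proof.* By Theorem D, $\Gamma$ has finitely many orbits on pairs consisting of an exceptional halfspace and a deep halfspace. So there is a uniform bound on the number of halfspaces between the two members of a nested pair of this type. This bounds the number of deep members of the chain.

All members of the chain separate an orbit point in $\mathfrak h_l$ from an orbit point outside $\mathfrak h_1$. So (5) bounds the number of shallow members. ∎

**Proposition 8.** *If there is an exceptional halfspace, then $X$ contains an infinite cube.*

*Proof.* Let $S$ be the orbit of an exceptional halfspace. It is countably infinite. For a vertex $x$ put $\sigma(x)=\{\mathfrak k\in S:x\in\mathfrak k\}$. Let $\Omega$ be the closure of $\{\sigma(go):g\in\Gamma\}$ in the compact metrizable $\Gamma$-space $2^S$.

*Step 1: some $T\in\Omega$ has infinite symmetric difference with $\sigma(o)$.* Suppose not. Then $\Omega$ is countable. A minimal nonempty closed invariant subset of $\Omega$ has an isolated point, by Baire's theorem. By minimality all its points are isolated, so it is finite. Thus some $T\in\Omega$ is fixed by a normal subgroup $\Gamma'$ of finite index.

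For $g\in\Gamma$, the set $gT\,\triangle\,T$ is finite and $\Gamma'$-invariant. All $\Gamma'$-orbits in $S$ are infinite, so $gT=T$. Hence $T=\emptyset$ or $T=S$, and $\sigma(o)$ is finite or cofinite. This contradicts deepness.

*Step 2: an infinite family of bounded height.* Take $T$ as in Step 1, and choose $g_j\in\Gamma$ with $\sigma(g_jo)\to T$. Let $\mathcal U$ be the set of halfspaces that avoid $o$ and contain $g_jo$ for all large $j$. Then $\mathcal U\subset\mathcal H$, and any two members of $\mathcal U$ meet. For each $\mathfrak k\in T\,\triangle\,\sigma(o)$, either $\mathfrak k$ or its complement belongs to $\mathcal U$. So $\mathcal U$ has infinitely many exceptional members.

Let $\mathcal V\subset\mathcal U$ be the set of halfspaces that avoid $o$ and contain an exceptional member of $\mathcal U$. Define the *height* of $\mathfrak k\in\mathcal V$ as the largest $p$ for which there is a chain $\mathfrak k_1\supsetneq\dots\supsetneq\mathfrak k_p=\mathfrak k$ in $\mathcal V$. By Lemma 7, all heights are at most $L$. Since $\mathcal V$ is infinite, there is a least $p$ such that the set $\mathcal V_p$ of members of height $p$ is infinite. The set $\mathcal V_{<p}$ of members of smaller height is finite.

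*Step 3: the cube.* Let $F\subset\mathcal V_p$ be finite, and put $\mathcal W_F=\mathcal V_{<p}\cup F$. The members of $\mathcal W_F$ meet pairwise. Any halfspace that avoids $o$ and strictly contains a member of $\mathcal W_F$ belongs to $\mathcal V_{<p}$.

By the Helly property, the convex set $\bigcap\mathcal W_F$ is nonempty. Let $x_F$ be its vertex closest to $o$. A halfspace avoiding $o$ contains $x_F$ if and only if it contains $\bigcap\mathcal W_F$. By the Helly property again, this happens if and only if it contains a member of $\mathcal W_F$. So the halfspaces containing $x_F$ and avoiding $o$ are exactly the members of $\mathcal W_F$.

It follows that the vertices $x_{F'}$, for $F'\subset F$, span a cube of dimension $|F|$. Letting $F$ increase gives an infinite cube. ∎

### 4.2. Proof of Theorem A

For each of the finitely many orbits of standard halfspaces, choose a representative and a basic homomorphism whose kernel preserves it. Restrict these homomorphisms to a common normal subgroup $\Gamma_0$ of finite index. Add their conjugates under representatives of $\Gamma/\Gamma_0$.

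By Lemma 3, we obtain basic homomorphisms $q_1,\dots,q_r$ on $\Gamma_0$. Conjugation by $\Gamma$ permutes their kernels $K_i$, and
$$\text{every standard halfspace is preserved by some }K_i.\tag{6}$$
So $N=\Gamma_0\cap\bigcap_iK_i$ is normal in $\Gamma$ and preserves every standard halfspace. For $g\in N$, every halfspace separating $o$ from $go$ is therefore shallow or exceptional.

By (5) and Lemma 7, a chain of such halfspaces has length at most $\max(m_0,L)$. This proves part 2.

If $X$ is complete, there are no exceptional halfspaces, by Proposition 8. Then (5) shows that the orbit $No$ is bounded. A group with a bounded orbit in a complete CAT(0) space has a fixed point [BH, II.2.8]. This proves part 1. ∎

### 4.3. Proof of Theorem B

Since the action is essential, every halfspace belongs to $\mathcal H$ and is deep. By Proposition 8, every halfspace is standard. Using (6), assign to each hyperplane one of the subgroups $K_i$ that preserves its two halfspaces.

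If $K_i\ne K_j$, then $K_iK_j$ has finite index in $\Gamma_0$. Indeed, $q_i(K_j)$ is a finitely generated normal subgroup of $\mathbb Z$ or of a hyperbolic surface group, so it is trivial or has finite index. The same holds for $q_j(K_i)$. If both are trivial, then $K_i=K_j$.

Let $\mathfrak h$ and $\mathfrak k$ be halfspaces preserved by distinct subgroups $K_i$ and $K_j$ respectively. The orbit $K_iK_jo$ is at finite Hausdorff distance from $\Gamma o$, so it meets every halfspace. Choose $a,b\in K_iK_j$ with $ao\in\mathfrak h$ and $bo\in\mathfrak k$. Since $ab^{-1}\in K_iK_j$, there is an element $g\in K_ia\cap K_jb$. Then $go\in\mathfrak h\cap\mathfrak k$. The same argument applies to the complementary halfspaces, so the two hyperplanes cross.

A partition of the hyperplanes into two nonempty families, each member of one crossing each member of the other, gives a product decomposition [CS, Lemma 2.5]. Since $X$ is irreducible, all hyperplanes were assigned the same subgroup $K_i$. This subgroup preserves every halfspace, so it acts trivially on $X$.

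Finally suppose that $X$ is finite-dimensional and $Q_i=\mathbb Z$. The image of $\Gamma$ in $\mathrm{Aut}(X)$ is then virtually cyclic and has unbounded orbits. Its elements are semisimple [Br], so it has a finite-index subgroup generated by a hyperbolic isometry. By the flat torus theorem for virtually abelian groups [BH, II.7.2], it preserves a geodesic line. ∎

### 4.4. Proof of Corollary C

1\. If no finite-index subgroup surjects onto $\mathbb Z$, then $r=0$ in Theorem A. So $\Gamma_0$ has a fixed point. Hence $\Gamma$ has a bounded orbit, and therefore a fixed point. Conversely, a surjection onto $\mathbb Z$ from a subgroup of index $d$ induces an action of $\Gamma$ on the standard cubulation of $\mathbb R^d$ with unbounded orbits.

2\. The group $N$ of Theorem A fixes a point, so a finite-index subgroup of $N$ fixes a vertex. If vertex stabilizers are finite, then $N$ is finite. Conversely, a finite product of surface groups and copies of $\mathbb Z$ acts freely on a finite-dimensional CAT(0) cube complex. Inducing from the finite-index subgroup gives the required action of $\Gamma$ on a finite power of that complex.

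3\. Here $\Gamma$ is torsion-free and of type $\mathrm{FP}_\infty$. So $\Gamma_0$ embeds in a product of surface groups and infinite cyclic groups. By [BHMS], a subgroup of type $\mathrm{FP}_\infty$ of such a product is virtually a product of surface groups and finitely generated free groups. A finite cover of $M$ is therefore homotopy equivalent to a compact nonpositively curved cube complex. For such Kähler manifolds the conclusion is [DP, Theorem D]. ∎

## 5. Proof of Theorem E

We may pass to a torsion-free subgroup of finite index. Then $\Gamma=\pi_1(M)$, where $M=\Gamma\backslash(D_1\times D_2)$ is compact Kähler. Here $D_1$ is the symmetric space of the first simple factor and $D_2$ is that of the remaining factors. By irreducibility, $\Gamma$ has dense orbits in each $D_i$.

By Margulis' normal subgroup theorem [Ma], finite-index subgroups of $\Gamma$ have finite abelianization. So there are no standard subgroups. It suffices to show that there are no exceptional ones. For then every member of $\mathcal H$ is shallow, in any action, and (5) gives bounded orbits.

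Suppose that $H$ is exceptional. Let $Y=M_H$, and let $u:Y\to I$ be given by Lemma 4 and Proposition 2.

*Step 1: $u$ splits.* The component $\beta$ of $\partial u$ along $D_1$ is a holomorphic 1-form on $Y$ with $\int_{B(y_0,R)}|\beta|^2=O(R)$. By Lemma 1 it is closed, so its coefficients do not depend on the $D_2$ variable. Hence
$$u(x_1,x_2)=u_1(x_1)+u_2(x_2)$$
on $D_1\times D_2$, with $u_1$ and $u_2$ pluriharmonic. Since $u$ is $H$-invariant, there is a homomorphism $\tau:H\to\mathbb R$ such that $u_1\circ h=u_1+\tau(h)$ and $u_2\circ h=u_2-\tau(h)$.

*Step 2: neither $u_i$ is constant.* Otherwise $u(\Gamma x)$ would be dense in $I$, because $\Gamma$ has dense orbits in each factor. This contradicts (4).

*Step 3: $\tau\neq0$.* Otherwise $u_1$ descends to $Y$. It attains a maximum on each regular level $L_a$. By the maximum principle, it is constant on the leaf through a maximum point. By Proposition 2(3), it is then constant on $L_a$. Thus $du_1\wedge du_2=du_1\wedge du\equiv0$, which contradicts Step 2.

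*Step 4: the regular levels have uniformly bounded diameter in $Y$.* By Step 3, $u_2$ maps $D_2$ onto $\mathbb R$. So each level of $u$ in $D_1\times D_2$ projects onto $D_1$. These levels are $H$-cocompact, so $H$ acts cocompactly on $D_1$.

The continuous function $|du_1|$ on $D_1$ is $H$-invariant and not identically zero, and $|du|\ge|du_1|$. Since the injectivity radius of $Y$ is bounded below, there are $R,\varepsilon>0$ such that
$$\int_{B(y,R)}|du|^2\ge\varepsilon\qquad\text{for every }y\in Y.$$
If $k$ disjoint $R$-balls are centered on $L_a$, then Proposition 2(1) gives $k\varepsilon\le2\Phi R\sup|du|$. So $L_a$ is covered by a bounded number of $2R$-balls. Since $L_a$ is connected, its diameter is at most a constant $D$ independent of $a$.

*Step 5: the contradiction.* Every $y\in Y$ lies within distance 1 of a regular level. By Step 4 and Proposition 2(2), every element of $\pi_1(Y,y)$ is represented by a loop that stays within distance $D+1$ of $y$. Thus $\pi_1(Y,y)$ is generated by loops of length at most $2D+3$.

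Fix $x_0\in\widetilde M$. Taking $y=Hgx_0$, we see that every conjugate $g^{-1}Hg$ is generated by a subset of the finite set $\{\gamma\in\Gamma:d(x_0,\gamma x_0)\le2D+3\}$. So $H$ has finitely many conjugates, and its normalizer has finite index in $\Gamma$.

Since $H$ has infinite index in $\Gamma$, it has infinitely many cosets in its normalizer. Each of these is a double coset $HgH$. This contradicts Theorem D with $H'=H$. ∎
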